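\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{conj*}{Conjecture}
\newtheorem*{mthm}{Main Theorem}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\naive}{\mathrm{naive}}
\newcommand{\spin}{\mathrm{spin}}
\newcommand{\ttimes}{\mathbin{\widetilde\times}}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Flatness of ramified unitary local models]{Flatness of wedge and spin local models\\ for ramified unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

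\begin{abstract}
Pappas and Rapoport conjectured that the wedge and spin conditions define a flat local model for a ramified, quasi-split unitary group in residual characteristic not $2$. Smithling proved that this model is topologically flat, and later showed by example that it need not be flat. We decide the conjecture for every rank, signature $(r,s)$, and parahoric level. It holds at all levels when $|r-s|\le 2$. For the other indefinite signatures it holds only at the self-dual level and in one family of signature $(n-1,1)$. We also decide when the wedge local model is flat, and at maximal parahoric level we find the exact locus where the spin model fails to be flat.
\end{abstract}
\maketitle

\section{Introduction}

The singularities of the integral models of PEL Shimura varieties constructed by Rapoport and Zink \cite{RZ} are those of their \emph{local models}, projective schemes defined by linear algebra. For a unitary group attached to a ramified quadratic extension, Pappas \cite{P} found that these schemes are usually not flat. Two further conditions, the wedge condition \cite{P} and the spin condition \cite{PR2}, were introduced to remove the torsion. In this paper we determine exactly when they do so.

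Let $F/F_0$ be a ramified quadratic extension of discretely valued fields of residual characteristic not $2$. Let $n=r+s\ge3$ with $r\ge s$, and put $m=\lfloor n/2\rfloor$. Call a nonempty set $I\subset\{0,\dots,m\}$ \emph{parahoric} unless $n$ is even, $m-1\in I$, and $m\notin I$. These sets index the conjugacy classes of parahoric subgroups of quasi-split $GU_n$. Attached to these data are $\OO_F$-schemes
\[
 M_I^\loc\subset M_I^\spin\subset M_I^\wedge\subset M_I^\naive
\]
with a common generic fiber, whose closure is $M_I^\loc$. They parametrize chains of submodules $\F_i$ of standard lattices $\Lambda_i$; see \S\ref{ss:moduli}.

\begin{conj*}[Pappas--Rapoport {\cite[7.3]{PR2}}]
The scheme $M_I^\spin$ is flat over $\OO_F$.
\end{conj*}

Smithling proved that $M_I^\spin$ and $M_I^\wedge$ are topologically flat for odd $n$ \cite{S1}, and that $M_I^\spin$ is topologically flat for even $n$ \cite{S2}. Most of what is known about the scheme structures concerns $s=1$. In that signature $M_{\{0\}}^\wedge$ is flat \cite{P}, and so is $M^\spin_{\{m\}}$ for even $n$ \cite{RSZ1}. But $M^\spin_{\{m\}}$ is not flat for odd $n\ge5$ \cite{S3}; see also \cite[Rem.~9.14]{RSZ2}. This led Smithling to a strengthened spin condition, which Luo \cite{L1} showed to give a flat model when $s=1$. For general $s$, Luo \cite{L2} has recently proved Pappas's conjecture that $M^\wedge_{\{0\}}$ is flat, provided that $r>s$ and the residual characteristic is at least $2s-1$. The analogous problem for even orthogonal groups is treated by Yang, Zachos, and Zhao \cite{YZZ}.

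For $s=0$ we have $M_I^\wedge=M_I^\spin=\operatorname{Spec}\OO_F$. Our result covers all other cases.

\begin{mthm}
Let $s\ge1$ and let $I$ be parahoric.
\begin{enumerate}
\item[(i)] $M_I^\spin$ is flat over $\OO_F$ if and only if one of the following holds:
\begin{enumerate}
\item[(a)] $r-s\le2$;
\item[(b)] $I=\{0\}$;
\item[(c)] $n$ is even, $s=1$, and $m\in I$.
\end{enumerate}
\item[(ii)] $M_I^\wedge$ is flat over $\OO_F$ if and only if $I=\{0\}$.
\item[(iii)] Suppose $I=\{\kappa\}$, and let $Z_\kappa$ be the closed subset of the special fiber of $M^\spin_I$ on which
\[
 \rank(\pi\otimes1\mid\F_\kappa)<s\quad\text{and}\quad
 \rank(\F_\kappa\to\Lambda_\kappa/\Lambda_{-\kappa})<\kappa .
\]
If $r-s\ge3$, then $Z_\kappa$ is the nonflat locus of $M_I^\spin$. If $n$ is odd, then $Z_\kappa$ is the nonflat locus of $M_I^\wedge$ in every signature.
\end{enumerate}
\end{mthm}

Thus in every rank there are indefinite signatures for which the conjecture holds at all levels. The strengthened model of \cite{S3} lies between $M_I^\loc$ and $M_I^\spin$, so Smithling's conjecture that it is flat follows in cases (a)--(c). Part (ii) includes Pappas's conjecture with no bound on the residual characteristic. When $I$ has several elements we obtain only an upper bound for the nonflat locus; see \S\ref{ss:locus}.

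As in G\"ortz \cite{G}, we embed the special fiber in an affine flag variety and treat one $\kappa\in I$ at a time. We show that unions of Schubert varieties there are cut out by linear forms in the Pl\"ucker coordinates. Flatness then follows from a bound on the dimension of the space in which the Pl\"ucker vector of $\F_\kappa$ is forced to lie. A reduction to linear equations was used for $GL_n$ by Muthiah, Weekes, and Yacobi \cite{MWY}. We obtain the bound from an action of $SL_2\times SL_2\times Sp_4$ on the exterior algebra, an instance of skew Howe duality \cite{H}. The nonflat cases are detected by infinitesimal points which generalize the example in \cite{S3}.

In \S\ref{s:models} we recall the local models. In \S\ref{s:afv} we prove the result on linear equations. In \S\ref{s:plucker} we deduce the Main Theorem from a dimension formula, which we prove in \S\ref{s:comb}.

\subsection*{Notation}
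We fix uniformizers $\pi\in F$ and $\pi_0=\pi^2\in F_0$. Our assertions may be checked after a faithfully flat base change, so we assume that $F_0$ is complete with algebraically closed residue field $k$. A subscript $k$ denotes the special fiber, and a subscript $\{\kappa\}$ is shortened to $\kappa$. We put $j^*=n+1-j$, $\Pi=\pi\otimes1$, and
\[
 N_s=\binom ns^2-\binom n{s-1}\binom n{s+1}
   =\dim H^0\bigl(\mathrm{Gr}(s,n),\OO(2)\bigr).
\]
Exponentials of bivectors and of alternating forms are taken with divided powers.

\section{Unitary local models}\label{s:models}

We recall the definitions from \cite{PR2,S1,S2} and make them explicit in the special fiber. Here $I\subset\{0,\dots,m\}$ is any nonempty subset.

\subsection{Pairings and lattices}
Give $V=F^n$ the Hermitian form $\phi(ae_i,be_j)=\bar ab\,\delta_{i,j^*}$, and set
\[
 \langle x,y\rangle=\tfrac12\operatorname{Tr}_{F/F_0}\bigl(\pi^{-1}\phi(x,y)\bigr),\qquad
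 (x,y)=\tfrac12\operatorname{Tr}_{F/F_0}\phi(x,y).
\]
For $0\le i<n$ let $\Lambda_i$ be the $\OO_F$-span of $\pi^{-1}e_1,\dots,\pi^{-1}e_i,e_{i+1},\dots,e_n$, and extend by $\Lambda_{i-n}=\pi\Lambda_i$. The dual of $\Lambda_i$ for the alternating form $\langle\ ,\ \rangle$ is $\Lambda_{-i}$.

\subsection{The moduli problems}\label{ss:moduli}
An $R$-point of $M_I^\naive$ is a family of $\Pi$-stable, locally direct summands $\F_i\subset\Lambda_i\otimes_{\OO_{F_0}}R$ of rank $n$, for $i\in n\mathbb Z\pm I$. The family must be compatible with the inclusions of lattices and with the isomorphisms $\pi\colon\Lambda_i\to\Lambda_{i-n}$, and must satisfy $\F_{-i}=\F_i^\perp$ and the Kottwitz condition
\[
 \det(T-\Pi\mid\F_i)=(T-\pi)^s(T+\pi)^r .
\]
The generic fiber is $\mathrm{Gr}(s,n)$, and on it $(\det\F_i)^{-1}\simeq\OO(2)$. The subscheme $M_I^\wedge$ is defined by
\[
 \textstyle\bigwedge^{s+1}(\Pi+\pi\mid\F_i)=0,\qquad\bigwedge^{r+1}(\Pi-\pi\mid\F_i)=0 .
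\]

Let $W=\bigwedge^n_F(V\otimes_{F_0}F)$. The Hodge star of $(\ ,\ )$, scaled to be an involution $a$, has eigenspaces $W_{\pm1}$ which separate the two families of Lagrangian subspaces. We choose its sign as in \cite[\S2.5]{S1}, so that a $\Pi$-stable Lagrangian on which the eigenvalue $\pi$ has multiplicity $s$ gives a line in $W_{(-1)^s}$. Put $W(\Lambda_i)_{\pm1}=W_{\pm1}\cap\bigwedge^n(\Lambda_i\otimes\OO_F)$. The subscheme $M_I^\spin\subset M_I^\wedge$ is defined by the spin condition
\[
 \textstyle\bigwedge^n\F_i\subset W(\Lambda_i)_{(-1)^s}\otimes R\quad\text{for all }i.
\]

For $r=s$, the models in \cite{PR2} are defined over $\OO_{F_0}$ and carry no wedge condition. This does not affect the Main Theorem, because our proofs of flatness for $r=s$ do not use that condition.

We use the following known results.

\begin{thm}\label{known}
Let $I$ be parahoric. Then $M^\loc_{I,k}$ is reduced \textup{(\cite[\S4]{PR2} and \cite{Z2})}. The scheme $M_I^\spin$ has the same underlying space as $M_I^\loc$, and so does $M_I^\wedge$ if $n$ is odd \textup{\cite{S1,S2}}.
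\end{thm}

By Nakayama's lemma, a scheme $M$ between $M_I^\loc$ and $M_I^\naive$ is flat at a point of $M_k$ if and only if $M_k=M^\loc_{I,k}$ near that point. So we may work in the special fiber.

\subsection{The special fiber at a vertex}\label{ss:vertex}
Fix $0\le\kappa\le m$ and put
\[
 A=\{1,\dots,\kappa,\kappa^*,\dots,n\},\qquad B=\{\kappa+1,\dots,n-\kappa\},\qquad d=\#B .
\]
Let $\epsilon_j=\pi^{-1}e_j$ for $j\le\kappa$ and $\epsilon_j=e_j$ otherwise. The $\epsilon_j$ and $\Pi\epsilon_j$ form a basis of $E=\Lambda_\kappa\otimes_{\OO_{F_0}}k$. Up to symmetry, the nonzero values of $(\ ,\ )$ on this basis are
\[
 (\Pi\epsilon_j,\epsilon_{j^*})=-(\epsilon_j,\Pi\epsilon_{j^*})=1\quad(j\le\kappa),\qquad
 (\epsilon_j,\epsilon_{j^*})=1\quad(j\in B).
\]
Its radical $E'$ is spanned by the $\Pi\epsilon_j$ with $j\in B$. Write $\bar E=E/\Pi E=\bar E_A\oplus\bar E_B$, so that $\bar E_A=\Lambda_\kappa/\Lambda_{-\kappa}$. Let $\pr\colon E\to\Pi E$ be the projection which kills the $\epsilon_j$. Define a bivector and two alternating forms by
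\begin{gather*}
 \beta=\sum_{j\le\kappa}\Pi\epsilon_j\wedge\Pi\epsilon_{j^*}+\sum_{j\in B}\epsilon_j\wedge\Pi\epsilon_{j^*},\\
 \gamma(x,y)=(\Pi x,y),\qquad \omega(x,y)=(\pr x,y)-(\pr y,x).
\end{gather*}
The form $\gamma$ is pulled back from a symplectic form on $\bar E_A$. Up to sign, $\beta$ represents the map $E^\vee=\Lambda_{-\kappa}\otimes k\to E$.

An $R$-point of $M^\naive_{\kappa,k}$ is therefore a $\Pi$-stable summand $\F=\F_\kappa\subset E_R$ of rank $n$ such that $\F$ is isotropic for $(\ ,\ )$, the image of $\beta$ in $\bigwedge^2(E_R/\F)$ is zero, and $\det(T-\Pi\mid\F)=T^n$.

We use three gradings of $\bigwedge E$. If a monomial in our basis has $i$ factors, of which $i'$ lie in $\Pi E$ and $i''$ lie in $E'$, then its weights are
\[
 h=i-n,\qquad g=2i'-n,\qquad g'=2i''-d .
\]
An element satisfies an inequality in these weights if all of its monomials do. Let $S^{\pm}\subset\bigwedge^nE$ be the reduction of $W(\Lambda_\kappa)_{\pm1}$.

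\begin{lem}\label{spinlem}
In $\bigwedge^nE$ we have $S^++S^-=\{g'\ge0\}$ and $S^+\cap S^-=\{g'>0\}$.
\end{lem}

\begin{proof}
We have $\Lambda_\kappa\otimes\OO_F=L'\perp L''$, where $L'$ is spanned by the $\Pi\epsilon_j$, $j\in B$, and $L''$ by the other basis vectors. Both $\pi^{-1}L'$ and $L''$ are unimodular. Hence $W_i=\bigwedge^iL'\otimes\bigwedge^{n-i}L''$ satisfies $aW_i=\pi^{2i-d}W_{d-i}$. For $i>d/2$, the eigenvectors in $W_i\oplus W_{d-i}$ are the elements $x\pm ax$ with $x\in W_i$, and these are congruent to $x$ modulo $\pi$. For $d$ even, $W_{d/2}$ is the direct sum of its two eigenlattices.
\end{proof}

\section{Affine flag variety}\label{s:afv}

Let $K=k((u))$, and define $\phi$ on $K^n$ and lattices $\lambda_i$ as before, with $u$ in place of $\pi$. Let $G=SU_n$ over $k((u^2))$. Our aim is to show that Schubert varieties for $G$ are defined by linear equations in the Pl\"ucker coordinates.

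\subsection{Embedding the special fiber}
For even $n$ let $\tau\in U_n$ exchange $e_m$ and $e_{m+1}$; for odd $n$ let $\tau=-1$. In both cases $\det\tau=-1$, and $\tau$ normalizes the standard Iwahori subgroup of $G$. It fixes the chain $\lambda_I$ unless $n$ is even and $m\in I$. Let $\Fl_I$ be the $LG$-orbit of $\tau^s\lambda_I$. This is a partial affine flag variety of $G$ \cite[\S4]{PR1}. By a Schubert variety we mean the reduced closure of an Iwahori orbit.

A point of $M^\naive_{I,k}(R)$ determines a self-dual chain of $R[[u]]$-lattices $L_i$, with $u\lambda_i\subset L_i\subset u^{-1}\lambda_i$ and $uL_i/u^2\lambda_i=\F_i$.

\begin{lem}\label{embed}
This construction embeds in $\Fl_I$ the closed subscheme of $M^\naive_{I,k}$ on which the $\F_\kappa$, $\kappa\in I$, satisfy the spin condition.
\end{lem}

\begin{proof}
\'Etale locally $L_\bullet=b\lambda_I$ with $b\in LU_n(R)$ \cite[\S4]{PR1}. The Fitting ideal of the $R[[u]]$-module $L_i/u\lambda_i$ is generated by $u^n/\det b$. By the Kottwitz condition it is also generated by $u^n$. So $\delta=\det b$ is a unit of $R[[u]]$ of norm $1$, and locally $\delta(0)=\pm1$. If $\delta(0)=1$, put $c=(1+\delta)/2$. Then $\diag(c,1,\dots,1,\bar c^{-1})$ is unitary, fixes $\lambda_I$, and has determinant $\delta$. It follows that $L_\bullet$ lies locally in the $LG$-orbit of $\lambda_I$ or of $\tau\lambda_I$.

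When these two orbits differ, they are distinguished by the family of the Lagrangian $\F_m$. As $\lambda_I$ is the point of signature $(n,0)$, the spin condition selects the orbit of $\tau^s\lambda_I$. The resulting map to $\Fl_I$ is a proper monomorphism.
\end{proof}

Put $\A_\kappa=M^\loc_{\kappa,k}\subset\Fl_\kappa$ if $\{\kappa\}$ is parahoric. In the remaining case, $n$ is even and $\kappa=m-1$. Then $\Fl_{\{m-1,m\}}=\Fl_{m-1}$, since an element of $G$ which fixes $\lambda_{m-1}$ fixes both isotropic lines in $\lambda_{m+1}/\lambda_{m-1}$, and we put $\A_{m-1}=M^\loc_{\{m-1,m\},k}$. In all cases $\A_\kappa\subset M^\spin_{\kappa,k}$ is a reduced union of Schubert varieties, by Theorem \ref{known}. By semicontinuity,
\begin{equation}\label{semicont}
 \dim H^0\bigl(\A_\kappa,(\det\F_\kappa)^{-1}\bigr)\ge N_s .
\end{equation}

\subsection{Frobenius splitting}\label{ss:split}
The flag varieties of $G$ are reduced, so each closed subscheme of finite type lies in a Schubert variety, and Schubert varieties are normal \cite[Thms.~6.1, 8.4]{PR1}.

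Let $X$ be a Schubert variety in a flag variety with base point $o$. Let $X'$ be a Schubert variety in a second flag variety, stable under the stabilizer of $o$. The twisted product
\[
 X\ttimes X'=\{(bo,bx')\mid b\in LG,\ bo\in X,\ x'\in X'\}
\]
is normal. For fixed $X$, every ordinary product $X\times X''$ lies in some $X\ttimes X'$.

In positive characteristic, the Demazure variety of any word is Frobenius split compatibly with those of its subwords. See \cite[Ch.~VIII]{M1} and \cite[Prop.~9.6]{PR1}; the proof, by the Mehta--Ramanathan criterion, does not need the words to be reduced (cf.\ \cite[\S5.4]{C}). The Demazure variety of a concatenation of two reduced words resolves $X\ttimes X'$. Hence $X\ttimes X'$ is split compatibly with all smaller twisted products. This has the following consequences, which pass to characteristic $0$ in the usual way \cite[\S\S1.2, 1.6]{BK}.
\begin{enumerate}
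\item[(F1)] Intersections of reduced unions of twisted products are reduced.
\item[(F2)] Sections of an ample line bundle extend from such a union to any twisted product containing it.
\end{enumerate}
Taking $X'=\{o\}$ gives the same statements for Schubert varieties.

\begin{prop}\label{vertexwise}
Let $I$ be parahoric. An $R$-point of $M^\naive_{I,k}$ lies in $M^\loc_{I,k}$ if and only if $\F_\kappa\in\A_\kappa(R)$ for all $\kappa\in I$.
\end{prop}

\begin{proof}
Necessity is clear. The projections $\Fl_I\to\Fl_\kappa$ are smooth, so the intersection of the inverse images of the $\A_\kappa$ is reduced by (F1). It lies in $M^\spin_{I,k}$, and hence in $M^\loc_{I,k}$ by Theorem \ref{known}.
\end{proof}

\subsection{Spinor coordinates}
For the rest of this section we take $\lambda_\kappa$ as the base point of $\Fl_\kappa$; the other case follows by applying $\tau$. The coefficient of $u^{-2}$ in $\phi(x,y)$ is a symmetric $k$-bilinear form on $K^n$, for which $\lambda_i^\perp=\lambda_{n-i}$. It is nondegenerate on $Q=u^{-N-1}\lambda_0/u^N\lambda_0$. We enlarge $N$ whenever necessary.

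Let $OG_\kappa$ be the $SO(Q)$-orbit of the isotropic subspace $\lambda_\kappa/u^N\lambda_0$, and let $\LL$ be its Pl\"ucker line bundle. Every Schubert variety of $\Fl_\kappa$ embeds in $OG_\kappa$. The variety $OG_m$ consists of maximal isotropic subspaces. On it $\LL=\PP^2$, and the sections of $\PP$ are the spinor coordinates.

The next lemma is proved by restricting to the loop group of a torus, in the spirit of \cite{Z1}.

\begin{lem}\label{spinor}
For a Schubert variety $X\subset\Fl_m$, the map $H^0(OG_m,\PP)\to H^0(X,\PP)$ is surjective.
\end{lem}

\begin{proof}
We grade by the rotation action $u\mapsto cu$. The lattices in $\Fl_m$ which contain $\lambda_0$ form a spinor variety of $SO_n$, and $\PP$ restricts to its ample generator. By \cite[\S9.f]{PR1} and the Demazure character formula \cite{M1}, $H^0(X,\PP)^\vee$ therefore has the character of a Demazure submodule of the basic representation of type $A_{n-1}^{(2)}$. By the twisted vertex operator construction \cite[Ch.~7]{FLM}, that representation has graded dimension
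\[
 \sum_jb_jq^j=2^{\lfloor(n-1)/2\rfloor}\prod_{i\text{ odd}}(1-q^i)^{1-n}
 =2^{\lfloor(n-1)/2\rfloor}\prod_{i\ge1}(1+q^i)^{n-1}.
\]
In view of (F2), it suffices to find, for each $j$, a set of $b_j$ spinor coordinates of degree $j$ which are independent on a large Schubert variety.

Let $v_1,\dots,v_n$ be an orthonormal basis of $k^n$, and put $\psi_{i,j}=u^{-1-j}v_i$. The spin module is $\bigwedge\langle\psi_{i,j}\mid j>0\rangle\otimes\mathbb S_0$, where $\mathbb S_0$ is the spin module of the span of the $\psi_{i,0}$. Let $L\supset\lambda_0$ be a point of $\Fl_m$, with pure spinor $y\in\mathbb S_0$. Let $f_1,\dots,f_n$ be polynomials in $u^{-1}$ over a finite local $k$-algebra, with constant term $1$ and $f_i\bar f_i=1$. By the neutral boson--fermion correspondence \cite{Y,HO}, the pure spinor of $\diag(f_1,\dots,f_n)L$ is
\[
 \prod_{i=1}^n\Bigl(\sum_\nu c_\nu Q_\nu(f_i)\,\psi_{i,\nu_1}\cdots\psi_{i,\nu_{2l}}\Bigr)\,y .
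\]
Here $\nu=(\nu_1>\dots>\nu_{2l}\ge0)$ runs over the strict partitions, $c_\nu$ is a power of $2$ up to sign, and $Q_\nu$ is Schur's $Q$-function, with the coefficients of $f_i$ as the one-row functions. The $Q_\nu$ form a basis of the universal coefficient ring for series with $f\bar f=1$ and constant term $1$ \cite[III.8]{Mac}.

Let $f_1,\dots,f_{n-1}$ be independent universal series, truncated above degree $j$, and let $f_n$ be the inverse of their product. Then the diagonal matrix lies in $LG$. The $\psi_{i,0}$ act invertibly. So the coordinates which involve no $\psi_{n,j'}$ with $j'>0$ give all the functions
\[
 \ell(y)\prod_{i<n}Q_{\nu^{(i)}}(f_i),
\]
where $\ell$ is a linear form on the span of the possible $y$. This span has dimension $2^{\lfloor(n-1)/2\rfloor}$. We obtain $b_j$ independent functions of degree $j$.
\end{proof}

\subsection{Pl\"ucker coordinates}
We pass from $m$ to $\kappa$ by a correspondence of the kind used in the proof of the PRV conjecture \cite{M2}.

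\begin{prop}\label{surj}
For a Schubert variety $X\subset\Fl_\kappa$, the Pl\"ucker coordinates span $H^0(X,\LL)$.
\end{prop}

\begin{proof}
In characteristic not $2$, the $SO(Q)$-module $H^0(OG_\kappa,\LL)$ is an exterior power of $Q$, or one half of the middle exterior power, and is simple. Thus it is spanned by Pl\"ucker coordinates, and we must extend a given $\sigma\in H^0(X,\LL)$ to $OG_\kappa$.

Let $f\colon T\to OG_\kappa$ be the bundle of triples $(L,L',L'')$ in which $L',L''\supset L$ are maximal isotropic, $L'\in OG_m$, and $L''$ lies in the family for which $L'\cap L''=L$ generically. The (half-)spin modules of $L^\perp/L$ attached to these two families are dual to each other. Hence $f_*(\PP\boxtimes\PP)=\LL\otimes\mathcal E$, where the fiber of $\mathcal E$ is the endomorphism algebra of a (half-)spin module. The identity defines a map $\delta\colon\LL\to f_*(\PP\boxtimes\PP)$. The dimension of the module is a power of $2$, so a multiple of the trace is a retraction of $\delta$. All of this commutes with base change. It is therefore enough to extend $\delta\sigma$ from $f^{-1}(X)$ to $T$.

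If $L\in\Fl_\kappa$, then $uL^\perp\subset L$, so $L'$ and $L''$ are lattices. They lie in $\Fl_m$ or $\tau\Fl_m$. Projection to $L'$ identifies the space of triples over $\Fl_\kappa$ with $\Fl_m\ttimes\widetilde S$, where $\widetilde S$ is the smooth projective variety of triples with $L'=\lambda_m$. Projection to $L''$ maps $\widetilde S$ birationally onto a Schubert variety $S$.

Choose a Schubert variety $X'\subset\Fl_m$ with $f^{-1}(X)\subset X'\ttimes\widetilde S$. After extending $\sigma$ to a larger Schubert variety by (F2), we may regard $\delta\sigma$ as a section on $X'\ttimes\widetilde S$. It descends to $X'\ttimes S$ by normality. Choose Schubert varieties with
\[
 X'\ttimes S\subset X'\times X''\subset X'\ttimes X'''.
\]
By (F2) the section extends to $X'\times X''$. By Lemma \ref{spinor} it is then a bilinear expression in the spinor coordinates of $L'$ and $L''$, and so it extends to $T$.
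\end{proof}

\begin{prop}\label{linear}
A reduced union $\A$ of Schubert varieties in a Schubert variety $X\subset\Fl_\kappa$ is cut out in $X$, as a scheme, by linear forms in the Pl\"ucker coordinates.
\end{prop}

\begin{proof}
We follow Ramanathan \cite{R}. For large $j$, the scheme $\A$ is cut out by the sections $\sigma\in H^0(X,\LL^{j+1})$ which vanish on it. Choose $X'$ with $X\times X\subset X\ttimes X'$. By (F1), the diagonal $X\ttimes\{o\}$ meets $\A\ttimes X'$ in the reduced diagonal of $\A$. So $\sigma$ on the former and $0$ on the latter glue to a section of $\LL\boxtimes\LL^j$. Extend it by (F2) and restrict to $X\times X$. This gives $\sigma=\sum\sigma_i\sigma_i'$, where the $\sigma_i\in H^0(X,\LL)$ vanish on $\A$. Now apply Proposition \ref{surj}.
\end{proof}

\section{Pl\"ucker vectors in the special fiber}\label{s:plucker}

In this section we prove the Main Theorem, assuming Theorem \ref{count}. We use the notation of \S\ref{ss:vertex}. For an $R$-point $\F$ of $M^\naive_{\kappa,k}$, with $R$ local, let $\xi$ denote a generator of $\bigwedge^n\F$.

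\subsection{Linear conditions}
Let $\zeta$ be an indeterminate, and let $\iota$ denote contraction. Let $D\subset\bigwedge^nE$ be the subspace fixed by the three operators
\begin{equation}\label{three}
 \exp(\zeta\beta)\wedge-,\qquad\textstyle\bigwedge(1+\zeta\Pi),\qquad\exp(\zeta\iota_\gamma).
\end{equation}
Then $\xi\in D\otimes R$ for every $\F$. Indeed, $\beta$ vanishes modulo $\F$, we have $\det(1+\zeta\Pi\mid\F)=1$, and $\gamma$ vanishes on $\F$. We also consider the condition
\[
 (\mathrm P_s)\qquad \exp(\zeta\iota_\omega)\,\xi\ \text{ satisfies }\ g\ge n-2s .
\]
Put $D^\pm=D\cap S^\pm$, and let $D_s\subset D^{(-1)^s}$ be the subspace defined by $(\mathrm P_s)$.

\begin{lem}\label{Plem}
Suppose that $\bigwedge^{s+1}(\Pi\mid\F)=0$. Then $\xi$ satisfies $g\ge n-2s$. It satisfies $(\mathrm P_s)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\omega|_\F$ is the pullback of an alternating form on $\bar E_R$;
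\item[(b)] the image of $\F$ in $\bar E_R$ is a direct summand;
\item[(c)] the image of $\F$ in $\bar E_{A,R}$ is a direct summand.
\end{enumerate}
\end{lem}

\begin{proof}
The hypothesis says that $\bigwedge^{s+1}(\F\to\bar E_R)=0$. By Laplace expansion, each monomial of $\xi$ has at least $n-s$ factors in $\Pi E$. Contraction with a form on $\bar E_R$ does not change the number of these factors, which gives (a).

In case (b), the summand $\F\cap\Pi E_R$ lies in the radical of $\omega|_\F$, because $\omega(x,y)=(x,y)$ for $x\in\Pi E_R$. So (a) applies.

In case (c), write $\F=\F^0\oplus\F^1$ with $\F^0=\ker(\F\to\bar E_{A,R})$. The projection $\theta\colon\F\to\F^1$ factors through $\bar E_R$. We have
\[
 (x,y)=(\pr x,y)+(\pr y,x)+(\bar x_B,\bar y_B),
\]
and $(\pr y,x)=0$ for $x\in\F^0$. Hence $\omega$ vanishes on $\F^0\times\F^0$, and $\omega(x,y)=-(\bar x_B,\bar y_B)$ for $x\in\F^0$ and $y\in\F$. The formula
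\[
 \omega(x,y)=\omega(\theta x,\theta y)+\omega(x-\theta x,\theta y)-\omega(y-\theta y,\theta x)
\]
now shows that (a) applies.
\end{proof}

\subsection{A criterion for lying in the local model}
By Lemma \ref{Plem}(b), we have $\xi\in D_s$ at every $k$-point of $\A_\kappa$. Since $\A_\kappa$ is reduced, it lies in $\mathbb P(D_s)$. On $M^\naive_{\kappa,k}$ the Pl\"ucker coordinates of $L_\kappa$ are linear forms in $\xi$. So Proposition \ref{surj} and (F2) give a surjection
\begin{equation}\label{lower}
 D_s^\vee\twoheadrightarrow H^0(\A_\kappa,\LL),
 \qquad\text{whence}\quad\dim D_s\ge N_s
\end{equation}
by \eqref{semicont}. This holds for all $0\le s\le m$. We prove the following in \S\ref{s:comb}.

\begin{thm}\label{count}\
\begin{enumerate}
\item[(i)] $\dim D_s=N_s$.
\item[(ii)] If $r-s\le2$, then $D_s=D^{(-1)^s}$.
\item[(iii)] If $\kappa=0$, then every element of $D$ which satisfies $(\mathrm P_s)$ lies in $D_s$, and $D=D_m$.
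\end{enumerate}
\end{thm}

\begin{cor}\label{criterion}
An $R$-point of $M^\naive_{\kappa,k}$ lies in $\A_\kappa$ if and only if $\xi\in D_s\otimes R$.
\end{cor}

\begin{proof}
By Lemma \ref{embed}, the scheme $M^\naive_{\kappa,k}\cap\mathbb P(D_s)$ lies in a Schubert variety of $\Fl_\kappa$. The map \eqref{lower} is an isomorphism by Theorem \ref{count}(i). So a linear form which vanishes on $\A_\kappa$ vanishes on $D_s$, and Proposition \ref{linear} applies.
\end{proof}

\subsection{The flat cases}
By Proposition \ref{vertexwise} and Corollary \ref{criterion}, to prove that a model is flat we must show that its points over local $k$-algebras satisfy $\xi\in D_s\otimes R$ at each $\kappa\in I$.

For $M_I^\spin$ with $r-s\le2$, this is Theorem \ref{count}(ii).

For $M^\wedge_0$ it follows from Theorem \ref{count}(iii) and Lemma \ref{Plem}(a), since $\omega=0$ when $\kappa=0$. Hence $M_0^\wedge$ and $M_0^\spin$ are flat.

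Finally let $n$ be even, $s=1$, and $m\in I$, and take an $R$-point of $M^\spin_{I,k}$. We mark $E$ and $\omega$ with the vertex. The Lagrangian $\Pi E_m$ has the wrong spin sign. So $\F_m\to\bar E_{m,R}$ is nonzero over the residue field, and by the wedge condition its image is a summand of rank $1$. Its kernel lies in the radical of $\omega_m|_{\F_m}$, and therefore $\omega_m|_{\F_m}=0$. For $\kappa\in I$, the pullback of $\omega_m$ along $E_\kappa\to E_m$ is
\[
 \omega_\kappa+\sum_{\kappa<j\le m}\epsilon_j^\vee\wedge\epsilon_{j^*}^\vee .
\]
The sum is a form on $\bar E_\kappa$, so it vanishes on $\F_\kappa$ by the wedge condition. Thus $\omega_\kappa|_{\F_\kappa}=0$, and $(\mathrm P_1)$ holds by Lemma \ref{Plem}(a).

This proves the sufficiency in parts (i) and (ii) of the Main Theorem.

\subsection{The nonflat cases}\label{ss:nonflat}
Let $J\subset\{1,\dots,n\}$ be disjoint from $J^*$. Call an index \emph{free} if it is not in $J\cup J^*$. A \emph{free pair} is a set $\{j,j^*\}$ of two distinct free indices. Suppose that we are given elements $x_j=x_{j^*}$ of an $\OO_F$-algebra $R$, for $j$ free, with $x_j^2=\pi_0$. We define $\F(J,x)$ by decomposing each $\Lambda_i\otimes R$ along the lines $Fe_j$. In the $j$th summand we take everything if $j\in J$, zero if $j\in J^*$, and the image of $\Pi+x_j$ if $j$ is free.

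This family satisfies all the conditions defining $M_I^\naive$, except perhaps the Kottwitz condition. The characteristic polynomial of $\Pi$ on it is
\[
 (T^2-\pi_0)^{\#J}\prod_{j\text{ free}}(T-x_j).
\]
Smithling's example in \cite{S3} is of this form, with $J=\emptyset$.

\begin{lem}\label{testspin}
Let $R$ be a $k$-algebra.
\begin{enumerate}
\item[(a)] If $n$ is even, then $\F(J,x)$ satisfies the spin condition with sign $(-1)^{\#J}$.
\item[(b)] Suppose that $x_l=0$, where either $n$ is odd and $l=m+1$, or $n$ is even and $l$ is free with $\max I<l\le m$. Then $\F(J,x)$ satisfies the spin condition with both signs.
\end{enumerate}
\end{lem}

\begin{proof}
The universal $\OO_F$-algebra for the $x_j$ is flat, and its generic fiber is a product of copies of $F$. Since $W(\Lambda_i)_{\pm1}$ is a direct summand, the spin condition over this algebra may be checked at the $F$-points. At such a point the eigenvalue $\pi$ has multiplicity $\#J+\#\{j\mid x_j=\pi\}$. This gives (a).

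For (b) with $n$ odd, argue in the same way after imposing $x_l=\pi$ or $x_l=-\pi$. For $n$ even, all lattices of the chain split along the orthogonal lines $F(e_l\pm e_{l^*})$. On these two lines use the images of $\Pi+\pi$ and $\Pi-\pi$. This changes the parity of the multiplicity, and does not change the family modulo $\pi$.
\end{proof}

\begin{lem}\label{test}
Let $\kappa\in I$. In each of the following cases, $\F(J,x)$ is an $R$-point of $M_I^\wedge$ which does not lie in $M_I^\loc$.
\begin{enumerate}
\item[(a)] $\#J=s-1$ and $R=k[\varepsilon]/(\varepsilon^2)$; the $x_j$ lie in $k\varepsilon$ and have sum $0$; and $x_j\ne0$ for some $j\le\kappa$.
\item[(b)] $\#J=s-2$ and $R=k[\varepsilon,\varepsilon']/(\varepsilon^2,\varepsilon'^2)$; and $x$ takes the values $\varepsilon,-\varepsilon,\varepsilon',-\varepsilon'$ on four free pairs in $A$ and is $0$ elsewhere.
\end{enumerate}
\end{lem}

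\begin{proof}
The characteristic polynomial is $T^n$. Each $(s+1)$-minor of $\Pi$ lies in the $(s+1-\#J)$th power of the maximal ideal, which is zero. So the point lies in $M_I^\wedge$.

At the vertex $\kappa$, a free pair with $j\le\kappa$ contributes to $\xi$ the factor $\xi_j=(\Pi+x_j)\epsilon_j\wedge(\Pi+x_j)\epsilon_{j^*}$. The operator $\exp(\zeta\iota_\omega)$ replaces each $\xi_j$ by $\xi_j+2\zeta x_j$ and fixes the other factors. In (a) this produces a monomial with coefficient $\pm2\zeta x_j$ and only $r-1$ factors in $\Pi E$. In (b) it produces one with coefficient $\pm4\zeta^2\varepsilon\varepsilon'$ and only $r-2$ such factors. Thus $(\mathrm P_s)$ fails.
\end{proof}

We now prove the necessity in parts (i) and (ii). Let $\kappa=\max I\ge1$. Values of $x$ not prescribed below are zero.

Suppose first that $s\le m-1$. Take $J=\{3,\dots,s+1\}$, $x_1=\varepsilon$, and $x_2=-\varepsilon$. By Lemma \ref{test}(a), $M_I^\wedge$ is not flat. If $r-s\ge3$, and $n$ is odd or $m\notin I$, then this point lies in $M_I^\spin$ by Lemma \ref{testspin}(b), with $l=m+1$ for odd $n$ and $l=m$ for even $n$. So $M_I^\spin$ is not flat.

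The remaining case of (i) has $n$ even, $m\in I$, and $2\le s\le m-2$. Here we take $J=\{5,\dots,s+2\}$ and apply Lemmas \ref{test}(b) and \ref{testspin}(a).

The remaining case of (ii) has $s=m$. Take $J=\{2,\dots,m\}$. If $n$ is odd, apply Lemma \ref{test}(a) with $x_1=\varepsilon$ and $x_{m+1}=-2\varepsilon$. If $n$ is even, consider $\F(J,0)\in M_I^\wedge(k)$. At $\kappa$ its Pl\"ucker vector is a monomial with $g'=0$ and spin sign $(-1)^{s-1}$. By Lemma \ref{spinlem} it violates the spin condition, so the point is not in $M_I^\loc$. \qed

\subsection{The nonflat locus}\label{ss:locus}
It remains to prove part (iii). For a $k$-point $\F$ of $M^\naive_{\kappa,k}$ put
\[
 \rho=\rank(\F\to\bar E),\qquad e=\rank(\F\to\bar E_A),\qquad e'=\rank(E'\to E/\F).
\]
These numbers are constant on Iwahori orbits, and $Z_\kappa$ is defined by $\rho<s$ and $e<\kappa$.

\begin{prop}
Outside $Z_\kappa$, the scheme $M^\spin_{\kappa,k}$ equals $\A_\kappa$. For odd $n$ the same is true of $M^\wedge_{\kappa,k}$.
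\end{prop}

\begin{proof}
Let $R$ be the local ring of the scheme in question at a closed point outside $Z_\kappa$, and let $\F$ be the universal point. If $\rho=s$, the wedge condition puts us in case (b) of Lemma \ref{Plem}. If $e=\kappa$, the image of $\F$ in $\bar E_{A,R}$ is $\gamma$-isotropic and contains a summand of rank $\kappa$. It then equals that summand, and we are in case (c). So $(\mathrm P_s)$ holds, and Corollary \ref{criterion} gives the first assertion.

For the second we must deduce the spin condition from the wedge condition. We have $s-e\le m-\kappa$. This is clear if $e=\kappa$. If $\rho=s$, then $s-e$ is the dimension of the image of $\ker(\F\to\bar E_A)$ in $\bar E_B$ at the closed point, and this image is isotropic.

Choose $x_1,\dots,x_e\in\Pi E_R$ and $y_1,\dots,y_e\in\F$ such that $\det\bigl((x_i,y_j)\bigr)$ is a unit. Since $\xi$ satisfies $g\ge n-2s$, we have
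\[
 x_1\wedge\dots\wedge x_e\wedge x'\wedge\xi=0\quad\text{for all }\textstyle x'\in\bigwedge^{s+1-e}E'.
\]
The contractions with the linear forms $(y_j,-)$ kill $\xi$ and $x'$. Applying all of them gives $x'\wedge\xi=0$. Thus no monomial of $\xi$ omits more than $s-e$ basis vectors of $E'$. Hence $g'\ge d-2(s-e)>0$, and Lemma \ref{spinlem} applies.
\end{proof}

By Proposition \ref{vertexwise}, it follows for every parahoric $I$ that $M_I^\spin$, and $M_I^\wedge$ if $n$ is odd, are flat outside the inverse images of the $Z_\kappa$, $\kappa\in I$.

\begin{prop}
Let $\{\kappa\}$ be parahoric. If $r-s\ge3$, then $M^\spin_\kappa$ is flat at no point of $Z_\kappa$. If $n$ is odd, then $M^\wedge_\kappa$ is flat at no point of $Z_\kappa$.
\end{prop}

\begin{proof}
We may assume that $n$ is odd or $s\le m-2$. The nonflat locus is closed and Iwahori-stable, so it suffices to treat one point $\F$ in each orbit which is open in $Z_\kappa$. Along a curve in $Z_\kappa$ through such a point, the triple $(\rho,e,e')$ is generically unchanged. We use this to determine $\F$.

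Each curve below has a parameter $y$ and lies in $M^\naive_{\kappa,k}$, as one reads off from \S\ref{ss:vertex}. A $k$-point of $M^\naive_{\kappa,k}$ with $\rho\le s$ lies in $\A_\kappa$ once $\xi$ has the correct spin sign, by Lemma \ref{Plem} and Corollary \ref{criterion}. By Lemma \ref{spinlem}, this is automatic when $e'<d/2$.

By the Bruhat decomposition we may take $\F$ to be spanned by basis vectors. Put $n_j=\dim\F\cap\langle\epsilon_j,\Pi\epsilon_j\rangle$. The conditions of \S\ref{ss:vertex} give $n_j+n_{j^*}\in\{1,2\}$ for $j\in A$, and $n_j+n_{j^*}\in\{2,3\}$ for $j\in B$.

Suppose that one of these sums is not $2$. As $\sum n_j=n$, there are $j\in A$ and $l\in B$ with $(n_j,n_{j^*})=(1,0)$ and $(n_l,n_{l^*})=(2,1)$. Then $e'<d/2$ and $\rho\ge e+e'+1$. Replacing $\Pi\epsilon_{l^*}$ by $\Pi\epsilon_{l^*}+y\Pi\epsilon_{j^*}$ raises only $e'$, and stays in $Z_\kappa$ unless $e'+1=d/2$. Replacing $\epsilon_l$ by $\epsilon_l+y\epsilon_j$ raises only $e$, and stays in $Z_\kappa$ unless $e+1=\kappa$. So both exceptions occur. Then $n$ is even and $\rho\ge m-1$, a contradiction. Hence $\F=\F(J,0)$ with $\#J=\rho$. Since $e<\kappa$, there is a free pair in $A$.

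\emph{Case $e'<d/2$.} Reserve a free pair in $A$. For odd $n$ let $l=m+1$. For even $n$ reserve also a free pair $\{l<l^*\}$ in $B$. If $\rho<s-1$, there is an unreserved free pair $\{j<j^*\}$. Replace $\Pi\epsilon_{j^*}$ by
\[
 \Pi\epsilon_{j^*}+y\epsilon_j\quad(j\in B),\qquad
 \Pi\epsilon_{j^*}+y\epsilon_l+\tfrac12y^2(\epsilon_l,\epsilon_l)\epsilon_j\quad(j\in A).
\]
This raises $\rho$ by one, and the reserved indices keep the curve in $Z_\kappa$. Therefore $\rho=s-1$.

Put $x=\varepsilon$ on the reserved pair in $A$. If $r-s\ge3$, there is an unreserved free pair, and we put $x=-\varepsilon$ on it. Lemmas \ref{testspin}(b) and \ref{test}(a) then show that neither model is flat at $\F$. Otherwise $n$ is odd, and we put $x_{m+1}=-2\varepsilon$ to see that $M_\kappa^\wedge$ is not flat at $\F$.

\emph{Case $e'=d/2$.} Here $n$ is even and all free pairs lie in $A$. Lemmas \ref{spinlem} and \ref{testspin}(a) give $\rho\equiv s\pmod 2$. If $\rho<s-2$, choose free indices $i<j\le\kappa$, and replace $\Pi\epsilon_{j^*}$ and $\Pi\epsilon_{i^*}$ by $\Pi\epsilon_{j^*}+y\epsilon_i$ and $\Pi\epsilon_{i^*}-y\epsilon_j$. This moves a Lagrangian of the nondegenerate summand of $E$ indexed by $A$ in a connected family, so it preserves the spin sign. It raises $\rho$ by two and stays in $Z_\kappa$. Therefore $\rho=s-2$. There are now at least four free pairs, and Lemmas \ref{testspin}(a) and \ref{test}(b) apply.
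\end{proof}

\section{Combinatorics}\label{s:comb}

In this section we prove Theorem \ref{count}. The lower bounds are known from \eqref{lower}. For the upper bounds we filter $\bigwedge E$ by spaces of polynomials on which our conditions can be read off.

\subsection{An action of $SL_2\times SL_2\times Sp_4$}
Realize the induced modules $\nabla(p)$ and $\nabla(q)$ of the two copies of $SL_2$ as the polynomials of degree at most $p$ in $x$, and of degree at most $q$ in $y$. For $Sp_4$, consider the graph of the matrix $\left(\begin{smallmatrix}X&Y\\Y&Z\end{smallmatrix}\right)$, a generic Lagrangian plane. A vector in it has coordinates
\[
 w_1,\quad w_2,\quad\eta=Xw_1+Yw_2,\quad\eta'=Yw_1+Zw_2 .
\]
These span the induced module $\nabla(1,0)$. The Pl\"ucker coordinates $1,X,Y,Z,Y^2-XZ$ span $\nabla(0,1)$. The module $\nabla(l,c)$ is spanned by the products of $l$ elements of the first list and $c$ elements of the second \cite[Thm.~3.1.2]{BK}.

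Choose an orthonormal basis $v_1,\dots,v_d$ of the span of the $\epsilon_j$, $j\in B$. Then $\bigwedge E$ is a tensor product of $d$ factors $\bigwedge\langle v,\Pi v\rangle$ and $\kappa$ factors $\bigwedge\langle a,b,a',b'\rangle$, where $(a,b,a',b')=(\Pi\epsilon_j,\epsilon_j,\Pi\epsilon_{j^*},\epsilon_{j^*})$. We omit wedge signs.

A factor of the first kind is the sum of the standard modules of the two copies of $SL_2$, by
\[
 (v\,\Pi v,\ 1)\leftrightarrow(1,\ x),\qquad(\Pi v,\ v)\leftrightarrow(1,\ -y).
\]
A factor of the second kind is $\nabla(1,0)^{\oplus2}\oplus\nabla(0,1)\oplus k^3$, by
\begin{align*}
 (aba',\ a,\ b,\ abb')&\leftrightarrow(w_1,\ w_2,\ \eta,\ \eta'),\\
 (aa',\ -1,\ ab'+ba',\ aa'bb',\ bb')&\leftrightarrow(1,\ X,\ 2Y,\ Z,\ Y^2-XZ).
\end{align*}
The second copy of $\nabla(1,0)$ is obtained from the first by $(a,b,a',b')\mapsto(a',b',-a,-b)$. The trivial part is spanned by $ab$, $a'b'$, and $ab'-ba'$.

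This makes $\bigwedge E$ a module for $H=SL_2\times SL_2\times Sp_4$. On the displayed bases one checks that our four operators are the following one-parameter subgroups of $H$:
\begin{align*}
 \exp(\zeta\beta)&:\ x\mapsto x+\zeta,\quad X\mapsto X-\zeta;\\
 \textstyle\bigwedge(1+\zeta\Pi)&:\ y\mapsto y-\zeta,\quad Y\mapsto Y+\zeta;\\
 \exp(\zeta\iota_\gamma)&:\ Z\mapsto Z+\zeta;\\
 \exp(\zeta\iota_\omega)&:\ w_1\mapsto w_1+\zeta w_2,\quad Y\mapsto Y-\zeta X,\quad Z\mapsto Z-2\zeta Y+\zeta^2X .
\end{align*}
Our three gradings come from cocharacters of $H$. On $\nabla=\nabla(p)\otimes\nabla(q)\otimes\nabla(l,c)$ they are
\begin{align*}
 h&=p-2\deg_x-2\deg_X+2\deg_Z+\deg_{w_1}-\deg_{w_2},\\
 g'&=p+q-2\deg_x-2\deg_y,\\
 g&=g'+2c+2\deg_{w_1}-4\deg_X-2\deg_Y .
\end{align*}

A tensor product of induced modules has a good filtration \cite[II.4.21]{J}. We fix a filtration of $\bigwedge E$ whose quotients are modules $\nabla$ as above. For a quotient with $p\equiv l\pmod2$ and $p\le l+2c$, put
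\[
 l_0=\min(p,l),\qquad i_0=(p-l_0)/2,
\]
and form the pairs
\[
 (\mu,\nu)=(l_0+q-2j,\ c-i_0),\qquad0\le j\le\min(l_0,q).
\]
Let $\Xi$ be the family of all these pairs, counted with multiplicity.

\subsection{A character identity}
Write $\chi_p(z)=z^p+z^{p-2}+\dots+z^{-p}$.

\begin{lem}\label{char}
$\sum_{(\mu,\nu)\in\Xi}\chi_\mu(z)\chi_\nu(z^2)=\sum_{s=0}^nN_sz^{n-2s}$.
\end{lem}

\begin{proof}
Expand the trace of $w^hz^{g-h}$ on $\bigwedge E$ in the $\chi_p(w)$. The coefficient of $\chi_0(w)$ is the coefficient of $w^0$ minus that of $w^2$. By counting monomials, this is the right-hand side of the lemma.

The traces on $\nabla(p)$ and $\nabla(q)$ are $\chi_p(w)$ and $\chi_q(z)$. By Weyl's formula, the trace on $\nabla(l,c)$ is
\[
 \frac{\chi_{l+2c+2}(w)\chi_l(z)-\chi_l(w)\chi_{l+2c+2}(z)}{\chi_2(w)-\chi_2(z)}
 =\sum_{\substack{0\le p\le l+2c\\p\equiv l\ (2)}}\chi_p(w)\chi_{l_0}(z)\chi_{c-i_0}(z^2).
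\]
To verify this equality, clear the denominator and use
\begin{gather*}
 (w^2+w^{-2})\chi_p(w)=\chi_{p+2}(w)+\chi_{p-2}(w),\\
 \chi_{l+2}(z)\chi_c(z^2)-\chi_l(z)\chi_{c-1}(z^2)=\chi_{l+2c+2}(z),
\end{gather*}
with $\chi_{-1}=0$ and $\chi_{-2}=-1$. So only the quotients used to define $\Xi$ contribute to the coefficient of $\chi_0(w)$, and each contributes $\chi_q(z)\chi_{l_0}(z)\chi_{c-i_0}(z^2)$. The Clebsch--Gordan formula finishes the proof.
\end{proof}

\subsection{Bounding the invariants}

\begin{lem}\label{bound}
Let $D'\subset D$ be defined by any selection of the conditions
\[
 g'\ge0,\qquad g'>0,\qquad(\mathrm P_s).
\]
Then $\dim D'$ is at most the number of triples $(\mu,\nu,t)$, with $(\mu,\nu)\in\Xi$ and $0\le t\le\nu$, which satisfy the corresponding selection of
\[
 2t\le\mu,\qquad2t<\mu,\qquad\mu+2\nu-4t\ge n-2s .
\]
\end{lem}

\begin{proof}
The selected conditions, the condition $h=0$, and invariance under \eqref{three} make sense in any $H$-module, and are preserved by homomorphisms. So $\dim D'$ is at most the sum of the dimensions of the corresponding subspaces of the quotients $\nabla$. Fix one quotient.

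An element of $\nabla$ fixed by \eqref{three} has the form $v(X+x,Y+y,w_1,w_2)$. Here $v(X,Y,w_1,w_2)\in\nabla(l,c)$ is independent of $Z$, with $\deg_Xv\le p$ and $\deg_Yv\le q$. All our conditions are homogeneous for the total degree in $x,y,X,Y,Z$. So let $v\ne0$ be homogeneous of degree $e$ in $X,Y$. The condition $h=0$ says that $v$ is a combination of the monomials
\[
 X^iY^{e-i}w_1^{i+(l-p)/2}w_2^{(l+p)/2-i}.
\]
Hence $p\equiv l\pmod2$ and $i_0\le i\le i_0+l_0$. Up to a fixed Laurent monomial in $w_1,w_2$, the polynomial $v$ is a binary form in $Xw_1$ and $Yw_2$.

Write $v=\eta^jv'$ with $\eta\nmid v'$, and put $t=e-i_0-j$. The dimension of a space of binary forms equals the number of its orders of vanishing at a given point. So it suffices to count the possible pairs $(j,t)$. Since $X^{i_0}\eta^j$ divides $v$, we have $t\ge0$ and $j\le\min(l_0,q)$. Put $\mu=l_0+q-2j$ and $\nu=c-i_0$.

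Write $v$ in terms of the spanning products of $\nabla(l,c)$ of degree $e$, and substitute $Z=Y^2/X$. This fixes $v$, kills $Y^2-XZ$, and turns $\eta'$ into $\eta Y/X$. Every surviving product has at least $e-c$ factors $\eta$ or $\eta'$. Therefore $j\ge e-c$, that is, $t\le\nu$. In particular $\nu\ge0$, so $(\mu,\nu)$ is one of the pairs in $\Xi$.

The terms of our element which do not involve $X,Y$ form $v(x,y,w_1,w_2)$. They have $g'=p+q-2e=\mu-2t$. This accounts for the first two conditions.

Finally apply $\exp(\zeta\iota_\omega)$ and keep the terms which do not involve $x,y$. As $\eta$ is fixed, we obtain
\[
 \eta^j\,v'(X,\ Y-\zeta X,\ w_1+\zeta w_2,\ w_2).
\]
Its component of weight $g=p+q+2c-2j-4(e-j)$ is $\eta^jv'(X,-\zeta X,\zeta w_2,w_2)$. This is nonzero, because the points $(X,-\zeta X,\zeta w_2,w_2)$ are dense in the hypersurface $\eta=0$. The weight equals $\mu+2\nu-4t$, which accounts for $(\mathrm P_s)$.
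\end{proof}

\subsection{Proof of Theorem \ref{count}}
Multiply Lemma \ref{char} by $z+z^{-1}$, and use $(z+z^{-1})\chi_\nu(z^2)=\chi_{2\nu+1}(z)$. The Clebsch--Gordan formula gives
\begin{equation}\label{CG}
 \sum_{(\mu,\nu)\in\Xi}\ \sum_{i=0}^{\min(\mu,2\nu+1)}\chi_{\mu+2\nu+1-2i}(z)
 =(z+z^{-1})\sum_sN_sz^{n-2s}.
\end{equation}

(i) We treat two consecutive signatures together. Let $1\le s\le m$. By Lemma \ref{spinlem}, the elements of $D_s+D_{s-1}$ satisfy $g'\ge0$ and $(\mathrm P_s)$, and those of $D_s\cap D_{s-1}$ satisfy $g'>0$ and $(\mathrm P_{s-1})$. Apply Lemma \ref{bound} to both spaces, putting $i=2t$ for the first and $i=2t+1$ for the second. We find that $\dim D_s+\dim D_{s-1}$ is at most the number of summands in \eqref{CG} with
\[
 \mu+2\nu+1-2i\ge n-2s+1 .
\]
This number is the coefficient of $z^{n-2s+1}$, namely $N_s+N_{s-1}$. By \eqref{lower}, we conclude that $\dim D_s=N_s$ and $\dim D_{s-1}=N_{s-1}$.

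(ii) In the same way, $\dim D^++\dim D^-$ is at most the total number of summands in \eqref{CG}. For even $n$ this is the coefficient of $z$, namely $N_m+N_{m-1}$. One of $D^\pm$ contains $D_m$ and the other contains $D_{m-1}$, so both inclusions are equalities. For odd $n$ it is the constant term $N_m+N_{m+1}=2N_m$. In this case $D^+=D^-\supset D_m$, and again equality holds.

(iii) If $\kappa=0$, then $\nu=0$ for all pairs in $\Xi$. By Lemma \ref{bound}, the subspace of $D$ defined by $(\mathrm P_s)$ has dimension at most the number of pairs with $\mu\ge n-2s$. This number is $N_s$ by Lemma \ref{char}, so the subspace equals $D_s$. Likewise $\dim D\le\#\Xi=N_m$, so $D=D_m$. \qed

\medskip
This completes the proof of the Main Theorem.

\end{document}
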